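\documentclass[draft]{IEEEtran}
\onecolumn
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}
\newtheorem{notat}{Notation}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Entropy, Bound States and Gaussian Eigenvectors of Polynomials in Random Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which polynomials in independent random permutation matrices have only locally Gaussian approximate null vectors. The coefficients are arbitrary matrices, and the polynomial need not be self-adjoint or normal. The property holds if and only if the limiting operator on the free group has no bound state, that is, no solution which is square summable, or which is periodic up to a phase along a line and square summable across it. This extends the Gaussian wave theorem of Backhausz and Szegedy to all operators of finite range for which it is true. The proof reduces every local limit to an equality case of an entropic Brascamp-Lieb type inequality. As an application, every eigenvector of a sum of $r\ge3$ random permutation matrices has asymptotically Gaussian entries, with variance at most one.
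\end{abstract}

\section{Introduction}
Eigenvectors of a large sparse random graph are expected to look like Gaussian processes around a typical vertex. For bounded degrees, the basic rigorous result is due to Backhausz and Szegedy:
\begin{thm}[\cite{BS19}]\label{thm_bs}
For $d\ge3$ and $\epsilon>0$ there exists $\delta>0$ such that, for all large $n$, the adjacency matrix $A$ of a random $d$-regular graph on $n$ vertices has the following property with probability at least $1-\epsilon$. If $x$ is a unit vector with zero sum and $|Ax-\lambda x|\le\delta$ for some $\lambda$, then the empirical distribution of the entries of $\sqrt n\,x$ is within $\epsilon$ of a centered Gaussian distribution of variance at most one.\footnote{Distances between distributions refer to a fixed metric for weak convergence. Degenerate Gaussian distributions are allowed throughout. A loss of variance cannot be avoided, since an approximate eigenvector may put part of its norm on $o(n)$ vertices.}
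\end{thm}

They show, moreover, that the entries around a random vertex are close to a multiple of the Gaussian wave on the regular tree \cite{Elon}. Their proof sets two estimates against each other. A counting argument bounds the entropy of a star from below by the entropies of its edges, and a heat flow argument shows that only Gaussian eigenvector processes can meet this bound. Counting inequalities of this kind go back to Bowen's $f$-invariant \cite{Bowen}; see also \cite{BS18}\cite{BBS}.

It is useful to recall what the known Gaussian limit theorems require of the operator:
\begin{itemize}
\item \cite{BS19} uses the symmetry of the regular tree and the explicit covariance of its Gaussian wave.
\item He, Huang and Yau \cite{HHY} use Green function estimates for random regular graphs. They treat eigenvectors at the spectral edge and obtain variance one.
\item Dembo and McKenzie \cite{DM} extend the entropy method to trees of finite cone type, for processes whose covariance is given by the Green function. This covers biregular graphs and, for generic configuration models including random lifts, an eigenvector drawn at random from a small spectral window.
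\end{itemize}

A general setting for the question is that of polynomials, with matrix coefficients, in independent random permutations. These include random lifts, directed graphs, non-backtracking operators and walks with steps of any bounded length. Their norms are understood through the theorem of Bordenave and Collins \cite{BC}. To our knowledge it has been open which of them satisfy the conclusion of Theorem~\ref{thm_bs}. Even for regular directed graphs, the available results concern delocalization and level sets \cite{LLTTY} rather than the distribution of the entries.

Not all polynomials do. A square summable null vector of the limiting operator can be copied at many places with arbitrary coefficients. There is also a less obvious obstruction. The sum of two permutation matrices has null vectors which alternate between $1$ and $-1$ along a long even cycle and vanish elsewhere, although its limit has no square summable null vector.

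In this paper we prove that these are the only two obstructions. No assumption is made on the covariance of the limit, and the proof uses no Green function. Section~\ref{sec_main} states the result. Section~\ref{sec_tree} contains the main new step: a trace identity shows that every local limit splits orthogonally along the tree into spaces of finite dimension. These spaces form a matrix system of the kind used by Kuhn and Steger \cite{KS} to construct boundary representations of free groups. (For a different link between such tempered representations and annealed entropy, see Austin \cite{Austin}.)

We then follow the two-sided plan of \cite{BS19} in these coordinates. Section~\ref{sec_entropy} derives an entropy inequality from the randomness of the permutations. Section~\ref{sec_gauss} proves the opposite inequality by Fisher information, as in the treatment of the Brascamp-Lieb inequality by Carlen and Cordero-Erausquin \cite{CC}, and shows that equality forces Gaussianity. Section~\ref{sec_cons} gives applications.

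\section{Gaussian Limits and Bound States}\label{sec_main}
Let $\Gamma$ be the free group on $s_1,\dots,s_r$, $r\ge2$, and put $S:=\{s_1^{\pm1},\dots,s_r^{\pm1}\}$. An $r$-tuple $\sigma$ of permutations of $[n]$ defines a right action $(v,g)\mapsto vg$ of $\Gamma$ on $[n]$. Fix matrices $a_g\in\R^{p\times m}$, $g\in\Gamma$, of which only finitely many are nonzero, and define
\begin{align}
(Lx)(v):=\sum_g a_g\,x(vg).
\end{align}
The formula makes sense both for $x\colon[n]\to\R^m$ and for functions on $\Gamma$. For functions on $[n]$ we write $\|x\|^2:=\frac1n\sum_v|x(v)|^2$.

The \emph{local law} $\mu_x$ is the distribution of $(x(vg))_{g\in\Gamma}$ for uniform $v\in[n]$. It is \emph{stationary}, meaning invariant under $X\mapsto X(h\,\cdot)$ for all $h\in\Gamma$. Let $\mathcal{G}_L$ be the set of laws of stationary Gaussian processes $X\colon\Gamma\to\R^m$ with $LX=0$ and $\EE|X(1)|^2\le1$.

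\begin{defn}
A \emph{bound state} of $L$ is a nonzero $\varphi\colon\Gamma\to\C^m$ with $L\varphi=0$ such that, for some $w\in\Gamma$ and some $\omega\in\C$ with $|\omega|=1$,
\begin{align}
\varphi(wg)=\omega\varphi(g)\quad\forall g,\qquad \sum_{g\in\langle w\rangle\backslash\Gamma}|\varphi(g)|^2<\infty .
\end{align}
The case $w=1$ is that of a square summable solution.
\end{defn}

\begin{thm}\label{thm_main}
Let $\sigma$ consist of $r$ independent uniform permutations of $[n]$. The following statements are equivalent:
\begin{enumerate}
\item $L$ has no bound state.
\item For every $\epsilon>0$ there exists $\delta>0$ such that, with probability tending to one as $n\to\infty$, every $x\colon[n]\to\R^m$ with $\|x\|\le1$ and $\|Lx\|\le\delta$ has $\mu_x$ within distance $\epsilon$ of $\mathcal{G}_L$.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem_complex}
Complex coefficients are covered by identifying $\C$ with $\R^2$. The complexification of the resulting real operator is $L\oplus\bar L$, which has a bound state exactly when $L$ does.
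\end{rem}
\begin{rem}\label{rem_unif}
For eigenvectors of a polynomial $A$, take $L=A-z$. If $\delta$ works for $z_0$, then $\delta/2$ works simultaneously for all $z$ with $|z-z_0|\le\delta/2$, with approximation by $\mathcal{G}_{A-z_0}$. So the Gaussian approximation is uniform on any compact set of values of $z$ without bound states.
\end{rem}
\begin{rem}
Statement 1) is preserved by direct sums. Hence any fixed number of approximate null vectors, of one such operator or of several, are asymptotically \emph{jointly} Gaussian.
\end{rem}

We use only three properties of random permutations. To state them, consider a coloring $c\colon[n]\times S\to\mathcal{A}$ with $\mathcal{A}$ finite. The \emph{star} of $c$ at $v$ is
\begin{align}
\big(c(v,s),\,c(vs,s^{-1})\big)_{s\in S}.\label{e_star}
\end{align}
The \emph{type} $\tau$ of $c$ is the empirical distribution of its $n$ stars. Let $\tau_i$ be the marginal of the pair indexed by $s_i$, and put $F(\tau):=H(\tau)-\sum_{i=1}^rH(\tau_i)$.

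\begin{defn}
A deterministic sequence of tuples $\sigma_n$, with $n\to\infty$ along a subsequence, is \emph{typical} if:
\begin{itemize}
\item[(T1)] Each $g\ne1$ fixes $o(n)$ points.
\item[(T2)] For each finitely supported $b\colon\Gamma\to\C$, the norm of $x\mapsto\sum_gb_gx(\cdot\,g)$ on functions on $[n]$ with zero sum is at most its norm on $\ell^2(\Gamma)$ plus $o(1)$.
\item[(T3)] For each finite $\mathcal{A}$ there is $C$ such that, for large $n$ and all $\tau$, at most $n^Ce^{nF(\tau)}$ colorings have type $\tau$.
\end{itemize}
A \emph{limit process} is a process whose law is a weak limit of $\mu_{x_n}$ along a typical sequence, where $\|x_n\|\le1$.
\end{defn}

\begin{thm}\label{thm_limit}
If $L$ has no bound state, then every limit process $X$ with $LX=0$ is Gaussian.
\end{thm}
Sections~\ref{sec_tree}--\ref{sec_gauss} are devoted to the proof of Theorem~\ref{thm_limit}.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
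\begin{itemize}
\item 1)$\Rightarrow$2) For uniform permutations, (T1) holds in probability for each $g$, as is seen by revealing the path of a vertex one step at a time. Property (T2) holds in probability for each $b$; this is the strong convergence theorem of \cite{BC}. Property (T3) holds with probability tending to one, with $C$ depending only on $|\mathcal{A}|$ and $r$ (Appendix~\ref{app_count}). It suffices to have (T2) for $b$ with rational real and imaginary parts, so there are countably many requirements.

Suppose that 2) fails for some $\epsilon$. For each $k$ we can then find an arbitrarily large $n$ and a tuple which meets the first $k$ requirements to accuracy $1/k$ and carries an $x$ with $\|x\|\le1$, $\|Lx\|\le1/k$ and $\mu_x$ at distance more than $\epsilon$ from $\mathcal{G}_L$. These tuples form a typical sequence, and the local laws are tight. A subsequential limit satisfies $LX=0$ and $\EE|X(1)|^2\le1$, but its law is not in $\mathcal{G}_L$. This contradicts Theorem~\ref{thm_limit}.
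\item 2)$\Rightarrow$1) In Appendix~\ref{app_conv} we build non-Gaussian approximate null vectors from any bound state.
\end{itemize}
\end{proof}

\section{Orthogonal Decomposition along the Tree}\label{sec_tree}
From now until the end of Section~\ref{sec_gauss}, $L$ and $X$ are as in Theorem~\ref{thm_limit}.

\begin{notat}
The Cayley tree of $\Gamma$ has directed edges $e=(e_-,e_+)=(g,gs)$, $s\in S$, and $\Gamma$ acts on it from the left.
\begin{itemize}
\item $\bar e$ is the reversed edge, and $e_s:=(1,s)$. Every edge is a translate of exactly one $e_s$.
\item $T_e$ is the set of vertices closer to $e_+$ than to $e_-$, and $B_R(g)$ is the ball of radius $R$ around $g$.
\item $f$ is a \emph{child} of $e$ if $f_-=e_+$ and $f\neq\bar e$. The set of descendants of $e$ in generation $k$ is $\DD_k(e)$. Thus $f\in\DD_k(e)$ if and only if $\bar e\in\DD_k(\bar f)$.
\end{itemize}
\end{notat}

Let $H_X$ be the closed span in $L^2$ of the variables $\xi_a(g):=X_a(g)-\EE X_a(g)$, where $1\le a\le m$ and $g\in\Gamma$. By stationarity, $\pi(h)\xi_a(g):=\xi_a(hg)$ defines an orthogonal representation. Note that $L\xi=0$.

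\begin{lem}\label{lem_pvm}
The representation $\pi$ extends to a real Hilbert space $\HH\supseteq H_X$ carrying orthogonal projections $P_A$, $A\subseteq\Gamma$, such that $P_\Gamma=I$, $P_AP_B=P_{A\cap B}$, $A\mapsto P_A$ is finitely additive, and $\pi(g)P_A\pi(g)^{-1}=P_{gA}$.
\end{lem}
\begin{proof}
Let $\phi$ be a bounded continuous function of finitely many coordinates. Apply (T2) to the function $v\mapsto\phi((x_n(vg))_g)$ minus its mean, and let $n\to\infty$. Since the variables $\phi(X)$ are dense in $L^2$, the norm of $\sum_gb_g\pi(g)$ on the complexification of $H_X$ is at most its norm in the regular representation. That is, $\pi$ is weakly contained in the regular representation.

By the standard characterizations of weak containment \cite[Appendix~F]{BHV}\cite[Appendix~H]{Kechris}, there is a sequence of $m$-tuples of vectors in $\ell^2(\Gamma;\ell^2)$ whose left translates have inner products converging to those of the $\xi_a(g)$. This sequence embeds $H_X$ isometrically and equivariantly in an ultrapower $\HH$ of $\ell^2(\Gamma;\ell^2)$, which we view as a real Hilbert space. Let $P_A$ be induced by multiplication by $1_A$.
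\end{proof}

We abbreviate $P_e:=P_{T_e}$. For every edge $e$ and vertex $o$,
\begin{align}
P_e+P_{\bar e}=I,\qquad P_{\{o\}}+\sum_{f\colon f_-=o}P_f=I.\label{e_part}
\end{align}
Fix any $R\ge1$ such that $a_g=0$ outside $B_R(1)$. Let $V_o$ be the span of the $\xi_a(g)$ with $g\in B_{R+1}(o)$, and let $V_e=V_{\bar e}$ be the span of those with $g\in B_R(e_-)\cup B_R(e_+)$. Then $V_e\subseteq V_{e_-}\cap V_{e_+}$. Define
\begin{align}
U_e:=P_eV_e,\qquad U_o:=\bigoplus_{e\colon e_-=o}U_e ,
\end{align}
where the sum is orthogonal, and let $\Pi_e$ be the orthogonal projection onto $U_e$. These spaces have finite dimension, and $\pi(g)U_e=U_{ge}$.

\begin{prop}\label{prop_tree}
\begin{enumerate}
\item For every vertex $o$ and edge $e$,
\begin{align}
V_o\subseteq U_o,\qquad U_e\subseteq\bigoplus_{f\in\DD_1(e)}U_f.\label{e_nest}
\end{align}
\item $\epsilon_k:=\max\{\|P_f\Pi_e\|\colon f\in\DD_k(e),\ e\textrm{ an edge}\}$ tends to zero as $k\to\infty$.
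\end{enumerate}
\end{prop}
\begin{proof}
\begin{enumerate}
\item We estimate
\begin{align}
\Delta:=\dim V_1-\sum_{i=1}^r\dim V_{e_{s_i}}
\end{align}
in two ways. First we show that $\Delta\le0$. For finite $B\subseteq\Gamma$, let $\mathcal{S}_B\subseteq(\R^m)^B$ be the range of the covariance matrix of $(\xi(g))_{g\in B}$. Attach an unknown $y_v\in\mathcal{S}_{B_{R+1}(1)}$ to each $v\in[n]$. For each $v$ and $i$, require
\begin{align}
y_v(g)=y_{vs_i}(s_i^{-1}g),\quad\forall g\in B:=B_R(1)\cup B_R(s_i).\label{e_glue}
\end{align}
By stationarity both sides belong to $\mathcal{S}_B$, so \eqref{e_glue} consists of $\dim V_{e_{s_i}}$ linear conditions. Hence the solution space has dimension at least $n\Delta$.

Given a solution, put $x(v):=y_v(1)$. Induction on the length of $g$ gives $y_v(g)=x(vg)$ on $B_{R+1}(1)$. So $x$ determines the solution, and $Lx=0$ because $L\xi=0$. Thus the kernel of $L$ on $[n]$ has dimension at least $n\Delta$.

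By (T1) and the method of moments, the spectral distribution of $L^{\top}L$ on $[n]$ converges weakly to that on $\ell^2(\Gamma)^m$. The latter has no atom at zero, since $L$ has no square summable solution. Therefore the kernel has dimension $o(n)$ (this is the easy half of L\"uck's approximation theorem \cite{Luck}), and $\Delta\le0$.

Second, let $Q_o$ and $Q_e$ be the orthogonal projections onto $V_o$ and $V_e$. By \eqref{e_part} we have $\dim V_e=\Tr[P_eQ_e]+\Tr[P_{\bar e}Q_{\bar e}]$. Since $\bar e_s$ is a translate of $e_{s^{-1}}$,
\begin{align}
\Delta=\Tr[P_{\{1\}}Q_1]+\sum_{s\in S}\Tr\big[P_{e_s}(Q_1-Q_{e_s})\big].\label{e_trace}
\end{align}
Each term is the trace of a product of two orthogonal projections, so it is nonnegative, and it vanishes only if the product does. As $\Delta\le0$, all these products vanish. After translation,
\begin{align}
P_{\{o\}}V_o=\{0\},\qquad P_eV_o=P_eV_e=U_e\quad\textrm{whenever }e_-=o.\label{e_key}
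\end{align}
Together with \eqref{e_part}, this gives $V_o\subseteq U_o$. Finally, $U_e\subseteq P_eV_{e_+}\subseteq P_eU_{e_+}=\bigoplus_{f\in\DD_1(e)}U_f$.

\item Suppose not. Then for some $e$ and $\eta>0$, infinitely many descendants $f$ of $e$ satisfy $\|P_f\Pi_e\|\ge\eta$. This inequality passes from a child to its parent, so by K\"onig's lemma it holds along an infinite ray.

For an end $\zeta$ of the tree, let $P_\zeta$ be the strong limit of the decreasing projections $P_f$ along a ray to $\zeta$. Distinct ends give mutually orthogonal projections, and $\pi(g)P_\zeta\pi(g)^{-1}=P_{g\zeta}$. For the end of our ray, $P_\zeta\Pi_e\ne0$ because $\Pi_e$ has finite rank. Since $P_\zeta U_e=P_\zeta V_e$, the space $K:=P_\zeta H_X$ is nonzero.

If $f$ points towards $\zeta$, then \eqref{e_key} gives $P_\zeta V_{f_-}=P_\zeta V_f\subseteq P_\zeta V_{f_+}$. So the spaces $P_\zeta V_o$ increase as $o$ moves towards $\zeta$. Their dimensions are bounded and any two rays to $\zeta$ merge, hence $K$ has finite dimension.

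The stabilizer of $\zeta$ is a cyclic group $\langle w\rangle$, possibly trivial, and it preserves $K$. Choose an eigenvector $u$ of $\pi(w)$ in the complexification of $K$, and set
\begin{align}
\varphi_a(g):=\ip{\xi_a(g)}{u}=\ip{\xi_a(1)}{\pi(g)^{-1}u}.
\end{align}
Then $L\varphi=0$, and $\varphi(wg)=\omega\varphi(g)$ for some $\omega$ of modulus one. Also $\varphi\ne0$, since $u$ is the projection of a vector in the complexification of $H_X$. The vector $\pi(g)^{-1}u$ lies in the range of $P_{g^{-1}\zeta}$, so these vectors are orthogonal for distinct cosets $\langle w\rangle g$. By Bessel's inequality $\varphi$ is a bound state, a contradiction.
\end{enumerate}
\end{proof}

Put $W_e:=U_e\oplus U_{\bar e}$ and $\Theta_e:=\Pi_e+\Pi_{\bar e}$. By \eqref{e_nest}, $W_e\subseteq U_{e_-}\cap U_{e_+}$, and for $k\ge1$,
\begin{align}
u&=\sum_{f\in\DD_k(e)}\Pi_fu,\quad\forall u\in U_e;\label{e_split}\\
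P_fu&=\Pi_fu,\quad\forall u\in W_e,\ f\in\DD_k(e).\label{e_PPi}
\end{align}
Write $U:=U_1$ and $D:=\dim U$, and observe that
\begin{align}
D=\sum_{i=1}^r\dim W_{e_{s_i}}.\label{e_scaling}
\end{align}

For $u\in\HH$, the orthogonal projection of $u$ onto $H_X$ is a centered random variable of variance at most $|u|^2$, which we denote by $X[u]$. The joint law of these variables is invariant under $\pi$. Let $Z$ be the random vector in $U$ with $\ip{Z}{u}=X[u]$ for all $u\in U$. Since $V_1\subseteq U$ and $R$ can be taken arbitrarily large, \emph{it suffices to prove that $Z$ is Gaussian}. We may assume $D\ge1$.

\section{An Entropy Inequality for Limit Processes}\label{sec_entropy}
Let $G$ be a standard Gaussian vector in $U$, independent of $Z$. With $h(\cdot)$ denoting differential entropy in $U$ or in $W_{e_{s_i}}$, define
\begin{align}
\Phi(t):=h(Z+\sqrt t\,G)-\sum_{i=1}^rh\big(\Theta_{e_{s_i}}(Z+\sqrt t\,G)\big),\quad t>0.
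\end{align}
\begin{prop}\label{prop_lower}
$\Phi(1)\ge0$.
\end{prop}
The idea is to add a Gaussian noise which nearly obeys the same linear recursion as the process, and whose entropy on the finite graph can be computed.

Let $Z(g,s)\in U_{e_s}$ be given by $\ip{Z(g,s)}{u}=X[\pi(g)u]$ for $u\in U_{e_s}$. For $s'\ne s^{-1}$, let $M_{s,s'}\colon U_{e_{s'}}\to U_{e_s}$ be the restriction of $\Pi_{e_s}\pi(s)$. On $U$-valued functions on $\Gamma$ or on $[n]$, define
\begin{align}
(Mz)(g,s):=\sum_{s'\neq s^{-1}}M_{s,s'}\,z(gs,s').
\end{align}
The case $k=1$ of \eqref{e_split} says that
\begin{align}
MZ=Z,\qquad\sum_{s'\ne s^{-1}}M_{s,s'}M_{s,s'}^{\top}=I.\label{e_coiso}
\end{align}
Fix $\rho\in(0,1)$. Let $\gamma(g,s)$ be independent standard Gaussian vectors in $U_{e_s}$, independent of $X$, and put
\begin{align}
N:=\sqrt{1-\rho^2}\,\sum_{k\ge0}\rho^kM^k\gamma,\qquad Y:=Z+N.\label{e_noise}
\end{align}
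By \eqref{e_coiso}, $(M^k\gamma)(g,s)$ is standard Gaussian. It depends only on the noise attached to the descendants of the edge $(g,gs)$ in generation $k$. Hence each $N(g,s)$ is standard Gaussian, and these vectors are independent for edges $e$ whose sets $T_e$ are disjoint. Let
\begin{align}
Y_{\rm out}:=(Y(1,s))_{s\in S},\quad Y_{\rm in}:=(Y(s,s^{-1}))_{s\in S},\quad Y_i:=\big(Y(1,s_i),Y(s_i,s_i^{-1})\big).
\end{align}
It follows that, whatever the value of $\rho$,
\begin{align}
\Phi(1)=h(Y_{\rm out})-\sum_{i=1}^rh(Y_i).\label{e_phi1}
\end{align}
The next lemma is a form of the star-edge inequality which accounts for the entropy of the noise. Its proof is in Appendix~\ref{app_count}.
\begin{lem}\label{lem_star}
$h(Y_{\rm out},Y_{\rm in})-\sum_{i=1}^rh(Y_i)\ge\frac D2\log\big(2\pi e(1-\rho^2)\big)$.
\end{lem}
\begin{proof}[Proof of Proposition~\ref{prop_lower}]
By \eqref{e_coiso} and \eqref{e_noise},
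\begin{align}
Y-\rho MY=(1-\rho)Z+\sqrt{1-\rho^2}\,\gamma.\label{e_innov}
\end{align}
Let $\Xi$ be the vector of values of \eqref{e_innov} at the indices $(s,s^{-1})$, $s\in S$. Then
\begin{align}
h(Y_{\rm out},Y_{\rm in})&\le h(Y_{\rm out})+h(\Xi)\label{e_a1}\\
&\le h(Y_{\rm out})+\frac D2\log\big(2\pi e\cdot2(1-\rho)\big),\label{e_a2}
\end{align}
where
\begin{itemize}
\item \eqref{e_a1} holds because $(MY)(s,s^{-1})$ is a function of $Y_{\rm out}$;
\item \eqref{e_a2} holds because $\Xi$ has dimension $D$ and $\EE|\Xi|^2\le D[(1-\rho)^2+1-\rho^2]=2D(1-\rho)$.
\end{itemize}
Lemma~\ref{lem_star} and \eqref{e_phi1} now give $\Phi(1)\ge\frac D2\log\frac{1+\rho}2$. Let $\rho\uparrow1$.
\end{proof}

\section{Gaussian Optimality and the Case of Equality}\label{sec_gauss}
\subsection{The Opposite Inequality}
The bound $\Phi\le0$ has the form of an entropic Brascamp-Lieb inequality, with \eqref{e_scaling} as its scaling condition. The projections $\Theta_{e_{s_i}}$ need not sum to the identity. Stationarity makes up for this, since it lets us examine each half of $W_e$ at a different endpoint of $e$.

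\begin{prop}\label{prop_upper}
$\Phi$ is nondecreasing and tends to zero as $t\to\infty$. If $\Phi(1)=0$, then for all $t>1$ the density $p_t$ of $Z+\sqrt t\,G$ satisfies
\begin{align}
\partial_v\partial_w\log p_t=0,\quad\forall s\in S,\ v\in U_{e_s},\ w\in U\ominus W_{e_s}.\label{e_mixed}
\end{align}
\end{prop}
\begin{proof}
The quantity $h(Z+\sqrt t\,G)-\frac D2\log(2\pi et)$ lies between $0$ and $\EE|Z|^2/(2t)$, and similarly for the projections. So \eqref{e_scaling} gives $\Phi(t)\to0$.

For an edge $e$, let $p_{e,t}$ be the density on $W_e$ of the vector representing $X[\cdot]$ plus $\sqrt t$ times an independent standard Gaussian vector. Put $J_e:=\int|\Pi_e\nabla\log p_{e,t}|^2p_{e,t}$. The Fisher information of $p_{e,t}$ is $J_e+J_{\bar e}$, and stationarity gives $J_{\bar e_s}=J_{e_{s^{-1}}}$. With $Z_t:=Z+\sqrt t\,G$ and $\psi:=\nabla\log p_t(Z_t)$,
\begin{align}
2\Phi'(t)&=\EE|\psi|^2-\sum_{s\in S}J_{e_s}\label{e_b1}\\
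&=\sum_{s\in S}\Big(\EE|\Pi_{e_s}\psi|^2-\EE\big|\EE[\Pi_{e_s}\psi\,|\,\Theta_{e_s}Z_t]\big|^2\Big)\label{e_b2}\\
&\ge0,
\end{align}
where
\begin{itemize}
\item \eqref{e_b1} is de Bruijn's identity;
\item \eqref{e_b2} uses $U=\bigoplus_sU_{e_s}$ and the fact that the score of a marginal is the conditional expectation of the projected score.
\end{itemize}
If $\Phi(1)=0$, then $\Phi'(t)=0$ for $t>1$, so $\Pi_{e_s}\psi$ is almost surely a function of $\Theta_{e_s}Z_t$. As $p_t$ is smooth and positive, \eqref{e_mixed} follows.
\end{proof}

\subsection{Decay along the Tree}
To solve \eqref{e_mixed} we transport it to distant edges. This needs three facts about the projections.
\begin{lem}\label{lem_decay}
Let $e$ be an edge and $j,k\ge1$.
\begin{enumerate}
\item If $f\in\DD_j(e)$ and $f'\in\DD_k(f)$, then $\Theta_{f'}\Theta_f\Theta_e=\Theta_{f'}\Theta_e$.
\item If $f'\in\DD_{2j}(e)$, then $\|\Theta_{f'}\Theta_e\|\le2\epsilon_j$.
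\item If $v\in U_{\bar e}$, then $\sum_{f\in\DD_k(e)}|\Pi_{\bar f}v|^2\le D|v|^2$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $f,f'$ as in 1), $u\in W_e$ and $u'\in W_{f'}$. By \eqref{e_part} and \eqref{e_PPi},
\begin{align}
\ip{u}{u'}=\ip{P_fu}{u'}+\ip{u}{P_{\bar f}u'}=\ip{\Pi_fu}{u'}+\ip{u}{\Pi_{\bar f}u'}=\ip{\Theta_fu}{u'}.
\end{align}
This proves 1). When $k=j$ we have $|P_fu|\le\epsilon_j|u|$ and $|P_{\bar f}u'|\le\epsilon_j|u'|$, so the first equality proves 2).

For 3), sum $\Tr[\Pi_{\bar f}\Pi_{\bar e}]$ over the $\Gamma$-orbits of all pairs $(e,f)$ with $f\in\DD_k(e)$. Choosing representatives with $\bar f=e_s$ and using \eqref{e_split} shows that the total is $\sum_s\dim U_{e_s}=D$. The pairs with a given $e$ lie in distinct orbits, and $|\Pi_{\bar f}v|^2\le\Tr[\Pi_{\bar f}\Pi_{\bar e}]\,|v|^2$.
\end{proof}

\subsection{The Functional Equation}
The last step is in the spirit of the Darmois-Skitovich theorem \cite{KLR}.
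\begin{proof}[Proof of Theorem~\ref{thm_limit}]
Propositions~\ref{prop_lower} and \ref{prop_upper} give $\Phi(1)=0$, so \eqref{e_mixed} holds.
\begin{enumerate}
\item We first pass to characteristic functions. Up to a constant factor, $p_t(ty)$ equals $e^{-t|y|^2/2}m_t(y)$, where
\begin{align}
m_t(y):=\EE\exp\big(\ip{y}{Z}-|Z|^2/(2t)\big)
\end{align}
is entire. The vectors $v,w$ in \eqref{e_mixed} are orthogonal, so $m_t\,\partial_v\partial_wm_t=\partial_vm_t\,\partial_wm_t$ for real $y$, and hence for complex $y$. Put $y=iu$ and let $t\to\infty$. Since $\EE|Z|^2<\infty$, the same equation holds on $U$ for $\chi(u):=\EE e^{iX[u]}$.

For $u\in\HH$ with $|u|<1$ we have $|\chi(u)-1|<\frac12$, so we can define
\begin{align}
\Psi(u):=\log\chi(u)+\tfrac12\EE X[u]^2 .
\end{align}
All arguments of $\Psi$ below lie in this unit ball. The function $\Psi$ is $\pi$-invariant and is $C^2$ on subspaces of finite dimension. It vanishes at zero together with its first two derivatives.

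We have shown that $\partial_v\partial_w\log\chi=0$ on the unit ball of $U$. Evaluating at zero shows that the quadratic term has the same property. Hence, by invariance,
\begin{align}
\partial_v\Psi(u)=\partial_v\Psi(\Theta_fu),\quad\forall f,\ u\in U_{f_-},\ v\in U_f.\label{e_func}
\end{align}
Let $\kappa(\eta)$ be the supremum of the norm of the Hessian of $\Psi|_{W_f}$ over all edges $f$ and all points of norm at most $\eta$. There are finitely many orbits of edges, so $\kappa(\eta)\to0$ as $\eta\downarrow0$.

\item Next we show that $b(u;v,w):=\partial_v\partial_w\Psi(u)$ vanishes for $u\in W_e$, $v\in U_{\bar e}$ and $w\in U_e$. All three vectors lie in $U_{e_+}$. Split $w$ by \eqref{e_split}, apply \eqref{e_func} to each child $f$ of $e$, and differentiate in the direction $v$. As $\Theta_fv=\Pi_{\bar f}v$, we obtain the case $k=1$ of
\begin{align}
b(u;v,w)=\sum_{f\in\DD_k(e)}b\big(\Theta_fu;\,\Pi_{\bar f}v,\,\Pi_fw\big).\label{e_iter}
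\end{align}
Each term on the right has the same form as the left side, with $f$ in place of $e$. So \eqref{e_iter} follows for all $k$ by induction, using \eqref{e_PPi} and Lemma~\ref{lem_decay}.1. For $k=2j$ with $j$ large,
\begin{align}
|b(u;v,w)|&\le\kappa(2\epsilon_j)\sum_{f\in\DD_{2j}(e)}|\Pi_{\bar f}v|\,|\Pi_fw|\label{e_c1}\\
&\le\kappa(2\epsilon_j)\sqrt D\,|v|\,|w|,\label{e_c2}
\end{align}
where \eqref{e_c1} uses Lemma~\ref{lem_decay}.2, and \eqref{e_c2} uses the Cauchy-Schwarz inequality, Lemma~\ref{lem_decay}.3 and \eqref{e_split}. By Proposition~\ref{prop_tree}.2, the bound tends to zero.

\item By the previous step, $\Theta_f$ can be replaced by $\Pi_f$ in \eqref{e_func}. Therefore
\begin{align}
\Psi(u)=\sum_{f\colon f_-=o}\Psi(\Pi_fu),\quad u\in U_o,\label{e_add}
\end{align}
because the two sides have the same gradient and vanish at zero. For $u\in U_e$, iterating \eqref{e_add} gives
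\begin{align}
|\Psi(u)|=\Big|\sum_{f\in\DD_k(e)}\Psi(\Pi_fu)\Big|\le\kappa(\epsilon_k)\sum_{f\in\DD_k(e)}|\Pi_fu|^2=\kappa(\epsilon_k)|u|^2\longrightarrow0 .
\end{align}
So $\Psi$ vanishes on each $U_e$, and by \eqref{e_add} it vanishes on $U$. Every linear functional of $Z$ thus has a characteristic function which is Gaussian near zero. It then has Gaussian moments of all orders, and so is Gaussian.
\end{enumerate}
\end{proof}

\section{Consequences for Random Graphs}\label{sec_cons}
Bound states can often be excluded by writing a solution at one point as a spread-out sum of its values far away.
\begin{lem}\label{lem_test}
Let $\Gamma$ act freely on a forest. Let $\varphi$ be a function on the vertices such that $|\varphi|$ is $\langle w\rangle$-invariant and square summable over the $\langle w\rangle$-orbits. Suppose that each $\alpha_k$ is supported on at most two spheres of the forest, that $\sup_k\|\alpha_k\|_2<\infty$, and that $\|\alpha_k\|_\infty\to0$. Then $\sum_g\alpha_k(g)\varphi(g)\to0$.
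\end{lem}
\begin{proof}
The stabilizer in $\langle w\rangle$ of a component is either trivial or generated by a translation along an axis. So an orbit meets a sphere in at most two points. Any fixed finite set of orbits therefore contributes $O(\|\alpha_k\|_\infty)$. The other orbits contribute at most $2\|\alpha_k\|_2$ times the $\ell^2$ norm of $|\varphi|$ over those orbits, which can be made arbitrarily small.
\end{proof}

\subsection{Random Regular Directed Graphs}
Let $(Ax)(v):=\sum_{i=1}^rx(vs_i)$. This is the adjacency operator of the permutation model of a random directed graph with all in-degrees and out-degrees equal to $r$.
\begin{cor}\label{cor_di}
Let $r\ge3$ and $\epsilon>0$. With probability tending to one, every eigenvector $x\in\C^n$ of $A$ with $\|x\|=1$ has $\mu_x$ within $\epsilon$ of the law of a stationary Gaussian process with values in $\C=\R^2$. For $r=2$ the same holds for eigenvalues outside any fixed neighborhood of zero, and statement 2) of Theorem~\ref{thm_main} fails for $L=A$.
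\end{cor}
\begin{proof}
For $r=2$, put $w:=s_1^{-1}s_2$. The function equal to $(-1)^j$ at $w^j$, $j\in\mathbb{Z}$, and to zero elsewhere is a bound state of $A$. By Remarks~\ref{rem_complex} and \ref{rem_unif}, it remains to show that $A-z$ has no bound state when $z\ne0$ or $r\ge3$.

Write the equation at $h\in\Gamma$ as $\sum_{j\in J}a_j\varphi(ht_j)=0$. Here $(a_j,t_j)=(1,s_j)$ for $1\le j\le r$, and $(a_0,t_0)=(-z,1)$, with the index $0$ omitted if $z=0$. Thus $|J|\ge3$. Join equation $h$ to variable $ht_j$ by an edge of color $j$. As the $s_j$ are free, this bipartite graph is a forest, on which $\Gamma$ acts freely. By Lemma~\ref{lem_test}, it suffices to express each $\varphi(g)$ as $\sum\alpha_k\varphi$ with $\alpha_k$ as in that lemma.

If $|z|^2\ge r$, use $\varphi(g)=z^{-k}\sum_{i_1,\dots,i_k}\varphi(gs_{i_1}\cdots s_{i_k})$.

If $|z|^2<r$, there is a probability vector $(c_j)_{j\in J}$ with positive entries such that $|a_j|^2$ is proportional to $c_j(1-c_j)$. Indeed, for $z=0$ take the uniform vector. Otherwise solve $|z|^2=c_0r^2/(r-1+c_0)$ for $c_0\in(0,1)$, and put $c_j:=(1-c_0)/r$ for $j\ge1$.

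Consider a variable $g$ reached through an edge of color $i$; at the start, $i$ is arbitrary. Averaging the equations adjacent to $g$ through the other colors gives
\begin{align}
\varphi(g)=\sum_{j\ne i}\sum_{l\ne j}\theta_{ijl}\,\varphi(gt_j^{-1}t_l),\qquad\theta_{ijl}:=-\frac{c_j}{1-c_i}\cdot\frac{a_l}{a_j}.\label{e_expand}
\end{align}
The numbers
\begin{align}
|\theta_{ijl}|^2\,\frac{1-c_i}{1-c_l}=\frac{c_j}{1-c_i}\cdot\frac{c_l}{1-c_j}
\end{align}
sum to one over $(j,l)$, and each is less than one because $|J|\ge3$. After $k$ iterations of \eqref{e_expand}, the coefficients $\alpha_k$ live on a sphere of radius $2k$. Their squared moduli are within a constant factor of the path probabilities of this Markov chain. Hence $\|\alpha_k\|_2$ is bounded and $\|\alpha_k\|_\infty\to0$.
\end{proof}

\subsection{Random Lifts}
Let $\mathcal{B}$ be a finite connected graph of minimum degree at least two which is not a cycle. After relabeling the fibers along a spanning tree, the adjacency matrix $A$ of a random $n$-lift of $\mathcal{B}$ is a polynomial in $r\ge2$ independent uniform permutations, with $m$ equal to the number of vertices of $\mathcal{B}$. The operator on $\Gamma$ is the adjacency operator of the universal cover. The following corollary applies to every approximate eigenvector, rather than to a randomly chosen eigenvector as in \cite{DM}.
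\begin{cor}
For all but finitely many $\lambda\in\R$, statement 2) of Theorem~\ref{thm_main} holds for $L=A-\lambda$.
\end{cor}
\begin{proof}
A bound state yields approximate null vectors in $\ell^2$ (Appendix~\ref{app_conv}), so there is none outside the spectrum of the cover. For all but finitely many $\lambda$ in the spectrum, the Green functions of the half-trees of the cover have finite boundary values $\zeta_e$ with $\im\zeta_e<0$ \cite[Section~4]{AS}. They depend only on the image of $e$ in $\mathcal{B}$ and satisfy $1/\zeta_e=\lambda-\sum_{f\in\DD_1(e)}\zeta_f$.

For a bound state $\varphi$, put $\eta_e:=\varphi(e_+)-\zeta_e\varphi(e_-)$. Then
\begin{align}
\eta_e=\zeta_e\sum_{f\in\DD_1(e)}\eta_f,\qquad\sum_{f\in\DD_1(e)}|\zeta_e|^2\,\frac{\im\zeta_f}{\im\zeta_e}=1 .
\end{align}
Every non-backtracking path meets a branching vertex within a bounded number of steps. Iterating as in Corollary~\ref{cor_di} and applying Lemma~\ref{lem_test} therefore gives $\eta_e=0$. The same holds with $\bar\zeta_e$ in place of $\zeta_e$, so $\varphi=0$.
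\end{proof}

\section{Discussion}
The two kinds of bound states enter the proof at different places. The absence of square summable solutions makes the terms of \eqref{e_trace} vanish, which already forces equality in the entropy inequality. The absence of bound states along lines is needed only to show that the equality cases are Gaussian.

Theorem~\ref{thm_main} does not identify the covariance of the limit, and it gives no rate of convergence. In particular, it does not exclude that an exact eigenvector keeps part or all of its norm on $o(n)$ vertices. Ruling this out in Corollary~\ref{cor_di} would require an argument which distinguishes exact eigenvectors from approximate ones.

\appendices
\section{Counting Colorings and Proof of Lemma~\ref{lem_star}}\label{app_count}
We first verify (T3) by the first moment computation of \cite{Bowen}\cite{BS18}. There are at most $e^{nH(\tau)}$ ways to assign to the vertices stars with empirical distribution $\tau$. For an assignment to come from a coloring, the $i$-th permutation must map the vertices whose $s_i$-pair is $(\alpha,\beta)$ onto those whose $s_i^{-1}$-pair is $(\beta,\alpha)$, for all $\alpha,\beta$. This has probability at most
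\begin{align}
\frac{1}{n!}\prod_{\alpha,\beta}\big(n\tau_i(\alpha,\beta)\big)!\le(n+1)^{|\mathcal{A}|^2}e^{-nH(\tau_i)}.
\end{align}
The permutations are independent and there are polynomially many types. Markov's inequality and a union bound give (T3) with probability at least $1-1/n$.

\begin{proof}[Proof of Lemma~\ref{lem_star}]
\begin{enumerate}
\item The Gaussian part of $(Y_{\rm out},Y_{\rm in})$ is non-degenerate, because the vectors $\gamma(s,s^{-1})$ do not enter $Y_{\rm out}$. The entropy of a vector plus independent non-degenerate Gaussian noise is continuous under $L^2$ convergence of the vector \cite{PW}. It therefore suffices to prove the lemma with $Z(g,\cdot)$ replaced by $\phi(X(g\,\cdot))$, where $\phi$ is a bounded continuous $U$-valued function of finitely many coordinates. We keep the notation $Y$. Along the typical sequence which defines $X$, put $z_n(v):=\phi((x_n(vg))_g)$.

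\item We realize the noise on $[n]$. In orthonormal bases, the entries of $M^k$ are combinations of words of length exactly $k$. By \eqref{e_coiso}, the squares of all their coefficients sum to $D$. Haagerup's inequality \cite{Haagerup} states that a combination of words of length $k$ has norm on $\ell^2(\Gamma)$ at most $k+1$ times the $\ell^2$ norm of its coefficients. Let $M_n$ be the restriction of $M$ to functions on $[n]$ with zero sum. Then (T2) gives
\begin{align}
\limsup_n\|M_n^k\|\le(k+1)\sqrt D .
\end{align}
Applying this to one $k$ with $\rho^k(k+1)\sqrt D<\frac12$, we find $C$ and $\theta<1$ such that $\|\rho^kM_n^k\|\le C\theta^k$ for all $k$ and all large $n$.

Let $\Lambda_n$ equal $(I-\rho M_n)^{-1}$ on functions with zero sum and the identity on constant functions. By (T1), $\Tr[M_n^k]=o(n)$ for each $k\ge1$. So, by dominated convergence,
\begin{align}
\log\det\Lambda_n=\sum_{k\ge1}\frac{\rho^k}{k}\Tr[M_n^k]=o(n).
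\end{align}
With $\gamma_n$ standard Gaussian in $U^n$, the vector $y_n:=z_n+\sqrt{1-\rho^2}\,\Lambda_n\gamma_n$ thus satisfies
\begin{align}
\frac1nh(y_n)\to\frac D2\log\big(2\pi e(1-\rho^2)\big),\qquad\sup_n\EE\|y_n\|^2<\infty.\label{e_hn}
\end{align}

The empirical distribution of the stars \eqref{e_star} of $y_n$ converges weakly, in probability, to the law of $(Y_{\rm out},Y_{\rm in})$. To see this, replace $\Lambda_n$ by $\sum_{k<K}\rho^kM^k$. The error in $\EE\|\cdot\|^2$ is $O(\theta^{2K})+o(1)$. For the truncated noise, (T1) gives convergence of the expected empirical averages of bounded continuous functions. Their variances are $O(1/n)$, since each star depends on the noise within a bounded distance. Now let $K\to\infty$.

\item Finally we quantize. Let $q$ divide $[-\ell,\ell)$ into intervals of length $\eta$ and send the rest of $\R$ to one extra symbol, where $\ell$ is a multiple of $\eta$. Applied to each coordinate, it turns $y_n$ into a random coloring with some type $\tau^{(n)}$. By (T3),
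\begin{align}
H(q(y_n))\le n\,\EE F(\tau^{(n)})+O(\log n).\label{e_Hq}
\end{align}
By the previous step, $\EE F(\tau^{(n)})\to H(q(Y_{\rm out},Y_{\rm in}))-\sum_iH(q(Y_i))$.

If a coordinate $y$ has second moment $m_2$ and leaves $[-\ell,\ell)$ with probability $\beta$, then $\beta\le m_2/\ell^2$ and
\begin{align}
h(y\,|\,q(y))\le(1-\beta)\log\eta+\frac\beta2\log\frac{2\pi em_2}{\beta}.
\end{align}
The right side is concave in $(\beta,m_2)$. Summing over the $nD$ coordinates and using \eqref{e_hn} gives
\begin{align}
\frac1nh(y_n)\le\frac1nH(q(y_n))+D\log\eta+o_\ell(1),\label{e_hq}
\end{align}
where the error tends to zero as $\ell\to\infty$, uniformly in $n$, for fixed $\eta$.

Combine \eqref{e_hn}, \eqref{e_Hq} and \eqref{e_hq}. Let $n\to\infty$, then $\ell\to\infty$, and then $\eta\to0$. In the last two limits, the entropy of a quantized vector plus its dimension times $\log\eta$ converges to its differential entropy \cite{Renyi}, since all our vectors have bounded densities and finite second moments. The star has dimension $2D$ and the dimensions of the $Y_i$ sum to $D$. So the terms in $\log\eta$ cancel, and the lemma follows.
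\end{enumerate}
\end{proof}

\section{Non-Gaussian Limits from Bound States}\label{app_conv}
Let $\varphi$ be a bound state; it is bounded. We first cut it off. If $w=1$, put $\varphi_k:=\varphi$ and $\ell_k:=1$.

If $w\ne1$, then $w$ translates an axis of the Cayley tree. Let $E_k$ be the set of vertices whose nearest point on the axis lies in a segment of $k$ periods, and put $\varphi_k:=\varphi1_{E_k}$ and $\ell_k:=k$. Only two edges join $E_k$ to its complement, so $\|L\varphi_k\|_2=O(1)$, whereas $\|\varphi_k\|_2^2$ and $\|\varphi_k\|_4^4$ are positive constants times $k$.

In both cases, take the real or the imaginary part, truncate to a large finite set, multiply by a constant and pass to a subsequence. This gives uniformly bounded, finitely supported $\psi_k\colon\Gamma\to\R^m$, a coordinate $a$ and a constant $c>0$ such that
\begin{align}
\|\psi_k\|_2^2\le\frac{\ell_k}2,\qquad\|L\psi_k\|_2^2=o(\ell_k),\qquad\sum_g\psi_{k,a}(g)^4\ge c\,\ell_k .
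\end{align}
Let $(\nu_h)_{h\in\Gamma}$ be independent, each the difference of two independent Poisson variables of mean $1/(2\ell_k)$. Their even cumulants all equal $1/\ell_k$. The stationary process
\begin{align}
X_k(g):=\sum_h\nu_{gh^{-1}}\psi_k(h)\label{e_poisson}
\end{align}
satisfies $\EE|X_k(1)|^2\le\frac12$ and $\EE|(LX_k)(1)|^2\to0$. The variable $X_{k,a}(1)$ has bounded sixth moment and fourth cumulant at least $c$. Hence a subsequence of $(X_k)$ converges in law to a non-Gaussian process. Since Gaussian laws form a closed set, there is $\epsilon>0$ such that the law of $X_k$ is at distance more than $2\epsilon$ from $\mathcal{G}_L$ for infinitely many $k$.

Given $\delta>0$, choose such a $k$ with $\EE|(LX_k)(1)|^2<\delta^2$. Define $x$ on $[n]$ by \eqref{e_poisson}, with independent variables $\nu_v$, $v\in[n]$. By (T1) and Chebyshev's inequality, $\mu_x$, $\|x\|^2$ and $\|Lx\|^2$ converge in probability to their counterparts for $X_k$. So with probability tending to one there is an $x$ with $\|x\|\le1$, $\|Lx\|\le\delta$ and $\mu_x$ at distance more than $\epsilon$ from $\mathcal{G}_L$. Thus statement 2) of Theorem~\ref{thm_main} fails.

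\end{document}
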